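# Bounded irrationality of boundary divisors on log Calabi–Yau fibrations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(X,B)\to Z$ be a Fano type log Calabi–Yau fibration, and let $S$ be a component of $B$ with coefficient at least $t$ and image $T\subset Z$. Birkar–Qu and Jiang–Qu bounded the number of components of a general fibre of $S\to T$. We bound the degree of irrationality of the generic fibre, in terms of $\dim X$ and $t$ alone, whenever $T$ has codimension at most four. This proves the Birkar–Loginov conjecture on degenerations of Fano varieties in every dimension. For $T$ of arbitrary codimension, we prove the same bound after a cover of bounded degree.

## 1. Introduction

We work over a field $k$ of characteristic zero. A *log Calabi–Yau fibration* $(X,B)\to Z$ consists of an lc pair and a contraction such that $K_X+B\sim_{\mathbb R}0$ over $Z$.

For a finitely generated field extension $L/F$ we use three invariants.

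- The *Stein degree* $\operatorname{sdeg}(L/F)$ is the degree over $F$ of the algebraic closure of $F$ in $L$.
- The *degree of irrationality* $\operatorname{irr}(L/F)$ is the minimum of $[L:F(x_1,\dots,x_n)]$ over all transcendence bases.
- The *correspondence degree* with projective space [LaM] is $\operatorname{corr}(L/F)=\min\,[L':L]\cdot\operatorname{irr}(L'/F)$, where $L'$ runs over the finite extensions of $L$.

They satisfy $\operatorname{sdeg}\le\operatorname{corr}\le\operatorname{irr}$.

Birkar and Loginov asked the following, over an algebraically closed field.

**Question** [BL, Question 1.4]. Let $(X,B)\to Z$ be a Fano type log Calabi–Yau fibration of dimension $d$. Let $S$ be a component of $B$ with coefficient $\ge t>0$ that is contracted to a point of $Z$. Is there a rational map $S\dashrightarrow C$ with rationally connected general fibres such that $\operatorname{irr}(C)$ is bounded in terms of $d,t$?

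### Previous results

- Birkar and Loginov [BL] answered the question for $d=2$, and for $d=3$ with $\dim Z\ge1$.
- Birkar and Qu [BQ24] treated Fano fibrations over curves in every dimension, assuming that the general fibre is $\epsilon$-lc. Their bound depends on $\epsilon$. The statement without this assumption is their Question 1.2, the Birkar–Loginov conjecture on degenerations of Fano varieties.
- Without an $\epsilon$-lc assumption, the known bounds in arbitrary dimension concern the weakest invariant, $\operatorname{sdeg}(K(S)/K(T))$. Birkar and Qu [BQ25, BQ26] bounded it when $\operatorname{codim}T\le1$; see also [O]. Jiang and Qu [JQ] bounded it for all $T$.

### New results

**Theorem 1.1.** For $d\in\mathbb N$ and $t\in(0,1]$ there is a number $N=N(d,t)$, independent of $k$, with the following property.

Let $(X,B)\to Z$ be a log Calabi–Yau fibration. Let $S$ be a prime divisor on or over $X$ with log discrepancy $a(S,X,B)\le1-t$. Let $T$ be its centre on $Z$, and suppose $\dim X-\dim T\le d$. Assume that $X$ is of Fano type over $Z$. More generally, it suffices that the generic fibre is rationally connected and that $Z$ is of klt type near the generic point of $T$. Then:

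1. If $\operatorname{codim}_ZT\le4$, then $\operatorname{irr}(K(S)/K(T))\le N$.
2. In all cases, $\operatorname{corr}(K(S)/K(T))\le N$.

**Corollary 1.2.** Let $k$ be algebraically closed. The Question has a positive answer for every $d$ when $\dim Z\le4$, and in fact $\operatorname{irr}(S)$ itself is bounded.

In particular, let $X\to Z$ be a klt Fano fibration of dimension $d$ over a smooth curve. Let $D$ be the reduction of an irreducible fibre, with $(X,tD)$ lc. Then $\operatorname{irr}(D)\le N(d,t)$.

**Corollary 1.3.** In the setting of Theorem 1.1, with $T$ of any codimension:

1. $\operatorname{sdeg}(K(S)/K(T))\le N$.
2. The closed points of degree $\le N$ over $K(T)$ are Zariski dense in the generic fibre of $S\to T$.
3. If $k$ is algebraically closed and $T$ is a point, then every positive-dimensional variety dominated by $S$ is covered by curves of gonality $\le N$. This applies in particular to the base of the maximal rationally connected fibration of $S$.

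Part 1 of Corollary 1.3 recovers the main theorems of [JQ], which we do not assume.

When $\operatorname{codim}T\ge5$ we do not remove the cover in Theorem 1.1(2). In that range the Question is answered only up to a cover of bounded degree.

The conclusion of Theorem 1.1(1) is best possible, in the following sense.

**Proposition 1.4.** Every geometrically integral variety of positive dimension with degree of irrationality $\delta$ is birational to a boundary component, with coefficient $1/\delta$, of a log Calabi–Yau pair on a klt Fano variety.

Thus, in a fixed dimension, having bounded degree of irrationality is *equivalent* to occurring birationally in such a boundary with coefficient bounded away from zero.

### Method

As in [BQ24, BQ25], we combine Mori fibre spaces, complements and toroidal models. We follow $S$ only as a valuation, so we may pass to terminal models even when $S$ gets contracted. At each step of the resulting tower we bound the residue field extension using logarithmic forms (§§3–4). The order of vanishing used there is a version of the weight function of [MN].

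This reduces the problem to divisors over klt singularities (§5). There we use the ACC for lc thresholds to show that a suitable sequence of plt blow-ups eventually gives the valuation a positive-dimensional centre. This allows induction on codimension.

## 2. Preliminaries

A variety is an integral quasi-projective $k$-scheme. A normal variety is geometrically integral over the algebraic closure of $k$ in its function field, so results on geometrically integral varieties apply to it. "Rationally connected" refers to a resolution over the algebraic closure. "Bounded" means bounded above in terms of $d$ and $t$. Decreasing $t$, we assume that it is rational.

A variety $X$ is *of Fano type* over $Z$ if there is a klt $\mathbb Q$-pair $(X,\Gamma)$ with $-(K_X+\Gamma)$ ample over $Z$. It is *of klt type* if this holds with $Z=X$.

A *divisorial valuation over $X$* is a valuation $v=\operatorname{ord}_S$, where $S$ is a prime divisor on or over $X$. Its residue field is $\kappa(v)=K(S)$. Given a contraction $X\to Z$, the restriction of $v$ to $K(Z)$ is either trivial or of the form $e\cdot w$, with $w$ divisorial and $e\in\mathbb N$. We call $w$ the *induced valuation*. In the trivial case, $w$ is the trivial valuation and $\kappa(w)=K(Z)$.

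A *generalised pair* $(X,B+\mathbf M)$ over $Z$ consists of an effective $\mathbb Q$-divisor $B$ and a $\mathbb Q$-divisor $M_W$, nef over $Z$, on a resolution $p:W\to X$. We put $M_X=p_*M_W$ and require $K_X+B+M_X$ to be $\mathbb Q$-Cartier. Log discrepancies are those of $(W,B_W)$, where
$$K_W+B_W+M_W=p^*(K_X+B+M_X).$$

### Results used

**(T1) Minimal models** ([BCHM, BZ]; over non-closed fields, [LyM] and [BQ26, §3]).

- For a klt pair $(X,B)$, any finite set of exceptional divisors with log discrepancy $\le1$ is the set of exceptional divisors of a projective birational morphism $Y\to X$ with $Y$ $\mathbb Q$-factorial.
- Generalised lc pairs have $\mathbb Q$-factorial dlt modifications.
- If $X$ is $\mathbb Q$-factorial and terminal, and $K_X$ is not pseudo-effective over $Z$, then some $K_X$-MMP over $Z$ ends with a Mori fibre space.
- If $X$ is $\mathbb Q$-factorial and of Fano type over $Z$, then every divisor has a terminating MMP over $Z$, and this MMP preserves Fano type.

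We also use [KM, Lemma 2.62]. Let $Y\to X$ be a birational contraction with $X$ $\mathbb Q$-factorial. If it has no exceptional divisor, it is an isomorphism. If it has exactly one, say $S$, then $-S$ is ample over $X$, and so $S$ is the full preimage of its image.

**(T2) Canonical bundle formula** ([F, FS]; [BQ26, Theorem 2.39]). Let $(X,B+\mathbf M)$ be generalised lc over $Z$. Let $g:X\to Y$ be a contraction over $Z$ with $K_X+B+M_X\sim_{\mathbb Q}0$ over $Y$. Then there is a generalised lc pair $(Y,B_Y+\mathbf N)$ over $Z$ such that
$$K_X+B+M_X\sim_{\mathbb Q}g^*(K_Y+B_Y+N_Y).$$
For every divisorial $w$ over $Y$,
$$a(w,Y,B_Y+\mathbf N)=\min\{a(v,X,B+\mathbf M)/e:\ v|_{K(Y)}=e\,w\}.$$

**(T3) Boundedness of Fano varieties** [B21]. There is $\ell=\ell(r)$ such that, on every terminal Fano variety of dimension $r$, the divisor $-\ell K$ is very ample, with degree bounded in terms of $r$.

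**(T4) Complements** ([B19, Theorems 1.7 and 1.8]; [BQ26, Theorem 5.10]). Fix $d$ and a rational number $\tau\in(0,1]$. There is $n=n(d,\tau)$ with the following property. Let $X$ be of Fano type over $Y$, with $\dim X\le d$. Let $D$ be a reduced divisor with $(X,\tau D)$ lc and $-(K_X+\tau D)$ nef over $Y$. Then, over a neighbourhood of any point of $Y$, there is an lc pair $(X,B^+)$ with $B^+\ge\tau D$ and $n(K_X+B^+)\sim0$.

**(T5) ACC** [HMX]. The lc thresholds of reduced $\mathbb Q$-Cartier divisors on klt varieties of fixed dimension satisfy the ascending chain condition.

**(T6) Toroidalisation** [ADK, Theorem 1.1]. Let $\mathcal V\to\mathcal T_0$ be a dominant morphism of projective varieties, and let $\mathcal S\subsetneq\mathcal V$ be closed. There are projective birational modifications $\mathcal W\to\mathcal V$ and $\mathcal T\to\mathcal T_0$, and a compatible toroidal morphism $(\mathcal W,\mathcal D)\to(\mathcal T,\Delta)$ of smooth varieties with snc boundaries. Moreover $\mathcal W\setminus\mathcal D$ maps isomorphically onto an open subset of $\mathcal V\setminus\mathcal S$.

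**(T7) Plt blow-ups** ([X, Lemma 1]; [JQ, Lemma 2.10]). Let $z$ be a closed point of a klt $\mathbb Q$-pair $(Z,B)$ of dimension $\ge2$. After shrinking $Z$, there are an effective $\mathbb Q$-Cartier divisor $H$ and a birational contraction $Y\to Z$ with the following properties. Its exceptional locus is a $\mathbb Q$-Cartier prime divisor $E$, which is the fibre over $z$. The pair $(Y,E+B_Y+H_Y)$ is plt and crepant to $(Z,B+H)$, where subscripts denote strict transforms. Finally, $-(K_Y+E+B_Y)$ is ample over $Z$.

We also use that projective varieties of Fano type are rationally connected [Z]. The constants in (T3) and (T4) do not depend on the field, by the Lefschetz principle.

### Localisation

Let $z$ be a point of $Z$. Choose functions $z_1,\dots,z_m$, regular near $z$, whose residues form a transcendence basis of $\kappa(z)/k$. Passing to generic fibres over $\mathbb A^m$ replaces $k$ by $k(z_1,\dots,z_m)$ and makes $z$ a closed point. Local rings, residue fields and log discrepancies over $z$ do not change. We call this *localising at $z$*.

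### Three lemmas

**Lemma 2.1.** Let $F\subset L\subset M$ be finitely generated extensions in characteristic zero.

(a) $\operatorname{irr}(M/F)\le\operatorname{irr}(M/L)\operatorname{irr}(L/F)$, and likewise for $\operatorname{corr}$.

(b) If $M'/L$ is finitely generated and $\operatorname{trdeg}_LM'\le\operatorname{trdeg}_LM$, then
$$\operatorname{corr}(M/F)\le\operatorname{corr}(M/L)\operatorname{corr}(M'/L)\operatorname{corr}(M'/F).$$

(c) If $\operatorname{trdeg}_FL=1$, then $\operatorname{irr}(L/F)\le\operatorname{irr}(M/F)$.

*Proof.* Part (a) for $\operatorname{irr}$ follows by joining transcendence bases.

For extensions $M_1,M_2$ of $F$ of equal transcendence degree, let $\delta_F(M_1,M_2)$ be the minimum of $[P:M_1][P:M_2]$ over their common finite extensions $P$ over $F$. Thus $\operatorname{corr}(M/F)=\delta_F(M,F(\mathbf x))$. Taking composita gives
$$\delta_F(M_1,M_3)\le\delta_F(M_1,M_2)\,\delta_F(M_2,M_3).$$
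The number $\delta_F$ does not increase if we shrink $F$ or adjoin the same variables to both fields. Now (a) for $\operatorname{corr}$ follows from the chain $M,\ L(\mathbf x),\ F(\mathbf y,\mathbf x)$. Part (b) follows from the chain $M,\ L(\mathbf x,\mathbf y),\ M'(\mathbf y),\ F(\mathbf z,\mathbf y)$.

For (c), put $\delta=\operatorname{irr}(M/F)$, and let $C$ be the regular projective $F$-curve with function field $L$. Choose a model $V$ of $M$ with a smooth morphism $V\to C$ and an étale morphism $V\to\mathbb A^n_F$ of degree $\delta$. Choose $p\in V$ lying over an $F$-point.

The differential of $V\to C$ at $p$ is nonzero on some $F$-rational direction. So the preimage of some $F$-line has a component dominating $C$. Its regular projective model $\Gamma$ has finite morphisms $\pi:\Gamma\to C$ and $g:\Gamma\to\mathbb P^1_F$ with $\deg g\le\delta$.

For general $a\in F$, the divisors $\pi_*g^*(a)$ and $\pi_*g^*(\infty)$ are disjoint. They are then the zero and polar divisors of the norm $h\in L$ of $g-a$. Hence $[L:F(h)]=\deg g\le\delta$. ∎

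**Lemma 2.2.** Let $X\to Y$ be a Fano type contraction, possibly the identity. Let $(X,B+\mathbf M)$ be generalised lc with $K_X+B+M_X\sim_{\mathbb Q}0$ over $Y$. Suppose $a(v,X,B+\mathbf M)\le1-t$. Then there is a klt $\mathbb Q$-pair $(X,B')$ with $K_X+B'\sim_{\mathbb Q}0$ over $Y$ and $a(v,X,B')\le1-t/2$.

*Proof.* Choose a klt pair $(X,\Gamma)$ with $A=-(K_X+\Gamma)$ ample over $Y$. Let $p:W\to X$ be a high log resolution on which $v$ is a divisor. Let $B_W$ and $\Gamma_W$ be the two crepant sub-boundaries.

For small rational $\epsilon>0$, the divisor $\Theta=(1-\epsilon)B_W+\epsilon\Gamma_W$ has coefficients $<1$, and its coefficient at $v$ is at least $t/2$. The divisor $(1-\epsilon)M_W+\epsilon p^*A$ is nef and big over $Y$. It is therefore $\mathbb Q$-linearly equivalent over $Y$ to some $G\ge0$ with $(W,\Theta+G)$ sub-klt.

Since $K_W+\Theta+G\sim_{\mathbb Q}0$ over $Y$, this sub-pair is crepant to $(X,B')$, where $B'=p_*(\Theta+G)\ge0$. ∎

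**Lemma 2.3.** In Lemma 2.2, suppose $\dim X\le d$. After shrinking $Y$ around the image of the centre of $v$, there is an lc pair $(X,B^+)$ with $a(v,X,B^+)<1$ and $n(K_X+B^+)\sim0$, where $n$ depends only on $d,t$.

*Proof.* Put $\tau=t/2$ and $v=\operatorname{ord}_S$. Let $\mu:X_1\to X$ be a $\mathbb Q$-factorial model extracting only $S$, or a small $\mathbb Q$-factorialisation if $S$ lies on $X$. Let $B_1\ge\tau S$ and $\Gamma_1$ be the crepant pullbacks of $B'$ and $\Gamma$.

For small $\epsilon$, the pair $(X_1,(1-\epsilon)B_1+\epsilon\Gamma_1)$ is klt with effective boundary. Its anti-log canonical divisor is nef and big over $Y$. So $X_1$ is of Fano type over $Y$.

Run an MMP over $Y$ for $-(K_{X_1}+\tau S)\sim_{\mathbb Q}B_1-\tau S\ge0$. It ends with a model $X_2$ on which $-(K_{X_2}+\tau S_2)$ is nef; here $S_2$ may be zero. The MMP is crepant for $B_1$, so $(X_2,\tau S_2)$ is klt. Let $B_2^+$ be given by (T4).

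On a common resolution $p:W\to X_1$, $q:W\to X_2$ we have
$$p^*(K_{X_1}+\tau S)\le q^*(K_{X_2}+\tau S_2)\le q^*(K_{X_2}+B_2^+).$$
So the crepant transform of $B_2^+$ on $X_1$ is at least $\tau S$. Its pushforward to $X$ is the required $B^+$. ∎

## 3. Fibrations with bounded generic fibre

**Proposition 3.1.** Fix $r,m,\delta\in\mathbb N$. There is $N_0=N_0(r,m,\delta)$ with the following property.

Let $X\to Y$ be a contraction of relative dimension $r$, and put $F=K(Y)$. Let $(X,B)$ be an lc pair with $n(K_X+B)\sim0$ for some $n\in\mathbb N$. Suppose that $X_F$ embeds in $\mathbb P^m_F$ so that $X_F$ and $\operatorname{Supp}B_F$ have degree $\le\delta$.

If $v$ is divisorial over $X$ with $a(v,X,B)<1$, and $w$ is the induced valuation of $F$, then $\operatorname{irr}(\kappa(v)/\kappa(w))\le N_0$.

Nothing is assumed about the special fibres of $X\to Y$ or about the centre of $w$.

### A finite set of charts

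**Lemma 3.2.** There are finitely many toroidal morphisms $\pi:(\mathcal W,\mathcal D)\to(\mathcal T,\Delta)$ of smooth projective $\mathbb Q$-varieties with snc boundaries, depending only on $r,m,\delta$, with the following property.

Let $F$ be any field of characteristic zero. Let $V\subset\mathbb P^m_F$ be geometrically integral of dimension $r$, and let $\Sigma\subset V$ be a reduced divisor, both of degree $\le\delta$. Then for some $\pi$ and some $\sigma\in(\mathcal T\setminus\Delta)(F)$, the fibre $\mathcal W_\sigma$ is integral and has a birational morphism to $V$. This morphism identifies $\mathcal W_\sigma\setminus\mathcal D_\sigma$ with an open subset of $V\setminus\Sigma$.

*Proof.* Geometrically reduced equidimensional subschemes of $\mathbb P^m$ of bounded degree have finitely many Hilbert polynomials. So the pairs $(V,\Sigma)$ define points of a projective flag Hilbert scheme $H$ over $\mathbb Q$. Let $(\mathcal V,\mathcal S)$ be its universal family.

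By Noetherian induction, it suffices to consider an integral closed subscheme $\mathcal T_0\subset H$ in which these points are dense, and to treat those lying in some dense open subset of $\mathcal T_0$.

By constructibility, the generic fibre of $\mathcal V_{\mathcal T_0}\to\mathcal T_0$ is geometrically integral. By flatness, $\mathcal V_{\mathcal T_0}$ is integral. Apply (T6) to this morphism and to $\mathcal S_{\mathcal T_0}$. Take a dense open subset of $\mathcal T_0$ over which $\mathcal T\to\mathcal T_0$ is an isomorphism, $\Delta$ is empty, and the fibres of $\pi$ are geometrically integral. ∎

Each $\pi$ is given by monomials in formal coordinates. Hence
$$\Omega=\Omega^1_{\mathcal W}(\log\mathcal D)/\pi^*\Omega^1_{\mathcal T}(\log\Delta)$$
is locally free of rank $r$. Over $\mathcal T\setminus\Delta$, the morphism $\pi$ is smooth and $\mathcal D$ is relatively snc.

The sheaf $\Omega^1_{\mathcal W}(\log\mathcal D)$ is locally generated by forms $d\log g$ with $g$ invertible outside $\mathcal D$. So we can cover each $\mathcal W$ by finitely many affine *charts* $U$, each carrying functions $g_1,\dots,g_r$ invertible on $U\setminus\mathcal D$, such that the $d\log g_i$ form a basis of $\Omega|_U$.

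The finitely many morphisms $(\pi,g):U\setminus\mathcal D\to\mathcal T\times\mathbb G_m^r$ are étale. Let $N_0$ bound the degrees of their fibres. Whenever $U$ meets $\mathcal W_\sigma$, we get
$$[F(V):F(g_1,\dots,g_r)]\le N_0.\tag{3.1}$$

### Logarithmic forms at a valuation

Let $K/F$ be an extension of function fields over $k$, of transcendence degree $r$. Let $v$ be divisorial on $K$, with $v|_F=e\,w$ and $w$ divisorial. Then $\kappa(v)/\kappa(w)$ also has transcendence degree $r$. Let $\Omega_v\subset\Omega^1_{K/F}$ be the $\mathcal O_v$-submodule generated by the forms $da$ with $a\in\mathcal O_v$.

**Lemma 3.3.**

(a) The module $\Omega_v$ is free of rank $r$ and contains $d\log g$ for every $g\in K^*$. For $h_1,\dots,h_r\in\mathcal O_v$, the $dh_i$ form a basis if and only if the residues $\bar h_i$ are algebraically independent over $\kappa(w)$.

(b) If $d\log g_1,\dots,d\log g_r$ is a basis of $\Omega_v$, then
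$$\operatorname{irr}(\kappa(v)/\kappa(w))\le[K:F(g_1,\dots,g_r)].$$

*Proof.* (a) The module is finitely generated and torsion-free, and it spans $\Omega^1_{K/F}$. So it is free of rank $r$.

Choose uniformisers and write $\varpi_w=b\,\varpi_v^e$ with $b$ a unit. Then $d\log\varpi_v=-e^{-1}d\log b\in\Omega_v$. Hence $\Omega_v$ contains every $d\log g$.

In particular, $da=a\,d\log a\in\mathfrak m_v\Omega_v$ for nonzero $a\in\mathfrak m_v$. So $d$ induces a surjection
$$\Omega^1_{\kappa(v)/\kappa(w)}\to\Omega_v/\mathfrak m_v\Omega_v.$$
Both spaces have dimension $r$, so this is an isomorphism. The last assertion follows from Nakayama's lemma.

(b) The lattice $\Lambda=\{\alpha\in\mathbb Z^r:v(g^\alpha)\in e\mathbb Z\}$ has index at most $e$. Choose a basis $\alpha_1,\dots,\alpha_r$ of $\Lambda$, and integers $m_j$ such that $h_j=g^{\alpha_j}\varpi_w^{-m_j}$ is a unit.

The $d\log h_j$ form a basis of $\Omega_v$, because nonzero integers are units. By (a), the $\bar h_j$ are algebraically independent over $\kappa(w)$. So $v|_{F(h)}$ is the Gauss valuation, with value group $e\mathbb Z$ and residue field $\kappa(w)(\bar h)$. The fundamental inequality for extensions of valuations gives
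$$e\,[\kappa(v):\kappa(w)(\bar h)]\le[K:F(h)]=[K:F(g)]\,[\mathbb Z^r:\Lambda]\le e\,[K:F(g)].\qquad∎$$

For a nonzero $\omega\in(\Omega^r_{K/F})^{\otimes n}$, let $\operatorname{wt}_v(\omega)\in\mathbb Z$ denote its order with respect to the lattice $(\bigwedge^r\Omega_v)^{\otimes n}$.

### Proof of Proposition 3.1

Put $K=K(X)$ and $s=\dim Y$. Choose a rational $n$-canonical form $\Theta$ on $X$ with divisor $-nB$. Its order along any divisorial valuation $u$ over $X$ is $n(a(u,X,B)-1)$.

Fix a nonzero $\theta\in\Omega^s_{F/k}$. If $w$ is divisorial, take
$$\theta=d\log\varpi_w\wedge dz_1\wedge\dots\wedge dz_{s-1},$$
where the $z_i\in\mathcal O_w$ lift a transcendence basis of $\kappa(w)/k$. Write $\Theta=\theta^{\otimes n}\otimes\omega$ with $\omega\in(\Omega^r_{K/F})^{\otimes n}$. On $X_F$, the form $\omega$ has divisor $-nB_F$.

Apply Lemma 3.2 to $(X_F,\operatorname{Supp}B_F)$, and put $(W,D)=(\mathcal W_\sigma,\mathcal D_\sigma)$. The form $\omega$ is regular on $W\setminus D$. By log canonicity, it has poles of order at most $n$ along $D$. So for each chart $U$ meeting $W$ we can write
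$$\omega=\varphi\,\eta^{\otimes n},\qquad\eta=d\log g_1\wedge\dots\wedge d\log g_r,\qquad\varphi\text{ regular on }U_\sigma.\tag{3.2}$$

**Case 1: $w$ is trivial.** Choose a chart containing the centre of $v$ on $W$. Then $v(\varphi)\ge0$. Since $a(v,X,B)<1$, the form $\omega$ has a pole along $v$, and therefore so does $\eta$.

After a monomial change of the $g_i$ in $\mathrm{GL}_r(\mathbb Z)$, we may assume that $v(g_i)=0$ for $i<r$. The pole of $\eta$ is simple, with residue
$$\pm v(g_r)\,d\log\bar g_1\wedge\dots\wedge d\log\bar g_{r-1}\ne0.$$
So $v(g_r)\ne0$, and $\bar g_1,\dots,\bar g_{r-1}$ are algebraically independent over $F$. The residue field of $v|_{F(g)}$ is therefore $F(\bar g_1,\dots,\bar g_{r-1})$. By (3.1), $\kappa(v)$ has degree at most $N_0$ over this field.

**Case 2: $w$ is divisorial.** Let $u$ be any divisorial valuation of $K$ inducing $w$. It has a centre on $X$, because $X\to Y$ is proper. Let $h_1,\dots,h_r\in\mathcal O_u$ lift a transcendence basis of $\kappa(u)/\kappa(w)$.

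The form $\theta\wedge dh_1\wedge\dots\wedge dh_r$ has a simple pole along $u$, since its residue is a nonzero multiple of $d\bar z\wedge d\bar h$. By Lemma 3.3(a), it follows that
$$\operatorname{wt}_u(\omega)=n\,a(u,X,B)\ge0.\tag{3.3}$$

As $\mathcal T$ is proper, $\sigma$ extends to a morphism $\operatorname{Spec}\mathcal O_w\to\mathcal T$. Let $\overline W$ be the normalisation of the closure of $W$ in $\mathcal W\times_{\mathcal T}\operatorname{Spec}\mathcal O_w$. It is finite over this fibre product, and proper and flat over $\mathcal O_w$. Choose a chart $U$ whose preimage $U'\subset\overline W$ contains the centre of $v$.

*We claim that $\varphi$ is regular on $U'$.* By normality and (3.2), it suffices to check this at each generic point $\xi$ of the special fibre of $U'$.

The field $\kappa(\xi)$ has transcendence degree $r$ over $\kappa(w)$, so $\xi$ defines a divisorial valuation $u$ inducing $w$. Moreover, $\kappa(\xi)$ is finite over the field generated by $\kappa(w)$ and the residues of regular functions on $U$. So we may choose $h_1,\dots,h_r$ as above to be regular functions on $U$.

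Then $dh_1\wedge\dots\wedge dh_r=b\,\eta$ with $b$ regular on $U$, and hence $b\in\mathcal O_u$. By Lemma 3.3(a), the left side generates $\bigwedge^r\Omega_u$, and $\eta$ belongs to this module. So $\eta$ is also a generator. By (3.3), $u(\varphi)=\operatorname{wt}_u(\omega)\ge0$. This proves the claim.

The claim gives $v(\varphi)\ge0$, and therefore
$$0\le n\operatorname{wt}_v(\eta)\le\operatorname{wt}_v(\omega)=n\,a(v,X,B)<n.$$
Since $\operatorname{wt}_v(\eta)$ is an integer, it is zero. So the $d\log g_i$ form a basis of $\Omega_v$. Lemma 3.3(b) and (3.1) finish the proof. ∎

## 4. Rationally connected fibrations

**Theorem 4.1.** Let $X\to Z$ be a contraction with rationally connected generic fibre and $\dim X\le d$. Let $(X,B+\mathbf M)$ be generalised lc, with $K_X+B+M_X\sim_{\mathbb Q}0$ over $Z$. Let $v$ be either the trivial valuation of $K(X)$ or a divisorial valuation with $a(v,X,B+\mathbf M)\le1-t$. Let $w$ be the induced valuation of $K(Z)$. Then $\operatorname{irr}(\kappa(v)/\kappa(w))$ is bounded.

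*Proof.* We construct generalised lc pairs $(X_i,B_i+\mathbf M_i)$ whose log canonical divisors are $\mathbb Q$-linearly trivial over $Z$, starting with $X_0=X$.

Given $X_i$, first replace it by a $\mathbb Q$-factorial dlt modification. Then $(X_i,0)$ is klt, and the negativity lemma gives $a(u,X_i,B_i+\mathbf M_i)\le a(u,X_i,0)$ for all $u$. So the crepant boundary on a $\mathbb Q$-factorial terminalisation of $(X_i,0)$ is effective. We may thus assume that $X_i$ is $\mathbb Q$-factorial and terminal.

If $\dim X_i=\dim Z$, stop. Otherwise the generic fibre of $X_i\to Z$ is rationally connected and positive-dimensional, so $K_{X_i}$ is not pseudo-effective over $Z$. Run a $K_{X_i}$-MMP over $Z$. This preserves terminality and is crepant for the generalised pair. After replacing $X_i$, we obtain a Mori fibre space $X_i\to X_{i+1}$ over $Z$. Give $X_{i+1}$ the generalised pair provided by (T2).

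The process stops at some $X_j$ with $j\le d$ and $K(X_j)=K(Z)$. Let $v_i$ be the valuation induced by $v$ on $K(X_i)$. By (T2), each $v_i$ is trivial or has log discrepancy $\le1-t$. By Lemma 2.1(a), it suffices to bound each $\operatorname{irr}(\kappa(v_i)/\kappa(v_{i+1}))$.

The generic fibre $V$ of $X_i\to X_{i+1}$ is a terminal Fano variety over $F=K(X_{i+1})$. By (T3), the system $|-\ell K_V|$ embeds $V$ over $F$ with bounded degree in a projective space of bounded dimension.

If $v_i$ is trivial, a general linear projection gives the bound.

If $v_i$ is divisorial, apply Lemma 2.3 to $X_i\to X_{i+1}$. After shrinking $X_{i+1}$, we get an lc pair $(X_i,B^+)$ with $a(v_i,X_i,B^+)<1$ and $n(K_{X_i}+B^+)\sim0$, where $n$ is bounded. Since $\operatorname{Supp}B^+_F\le nB^+_F\sim-nK_V$, this support has bounded degree. Proposition 3.1 gives the bound. ∎

## 5. Divisors over klt singularities

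**Theorem 5.1.** Let $(Z,B)$ be a klt $\mathbb Q$-pair. Let $v=\operatorname{ord}_S$ satisfy $a(v,Z,B)\le1-t$, and let its centre be a point $z$ of codimension $d$. Then $\operatorname{corr}(\kappa(v)/\kappa(z))$ is bounded. If $d\le4$, then $\operatorname{irr}(\kappa(v)/\kappa(z))$ is bounded.

If $d=1$, then $\kappa(v)=\kappa(z)$. So assume $d\ge2$. After localising, $z$ is closed and $\dim Z=d$. We regard the residue fields of all centres of $v$ as subfields of $\kappa(v)$.

Let $X$ be a normal variety, birational over $Z$, on which $v$ is centred at a closed point $x$. A *good blow-up* of $X$ consists of a birational contraction $Y\to X$ and an lc $\mathbb Q$-pair $(Y,E+B_Y)$ such that:

- $Y$ is $\mathbb Q$-factorial, the reduced fibre over $x$ is the prime divisor $E$, and $(Y,E)$ is plt;
- $E$ is of Fano type over $\kappa(x)$;
- $K_Y+E+B_Y\sim_{\mathbb Q}0$ over $X$, and $a(v,Y,E+B_Y)\le1-t$.

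Here $E$ is normal and geometrically connected over $\kappa(x)$, hence geometrically integral. Adjunction gives an lc pair $(E,B_E)$ with
$$K_E+B_E=(K_Y+E+B_Y)|_E\sim_{\mathbb Q}0.$$
Theorem 4.1 therefore applies to $(E,B_E)\to\operatorname{Spec}\kappa(x)$.

After shrinking, *$Z$ itself has a good blow-up*. To see this, take a small $\mathbb Q$-factorialisation of the blow-up in (T7). The exceptional divisor is $\mathbb Q$-Cartier, so its strict transform is still the whole fibre. By adjunction, that strict transform carries a klt pair with nef and big anti-log canonical divisor, so it is of Fano type.

The next lemma follows the adjunction argument in [JQ, Lemma 4.1].

**Lemma 5.2.** Let $Y\to X$ be a good blow-up. Put $F=\kappa(x)$, and let $C\subset E$ be the closure of the centre of $v$.

(a) If $C=E$, then $\operatorname{irr}(\kappa(v)/F)$ is bounded.

(b) If $C\ne E$, there is a divisorial valuation $u$ over $E$ with centre $C$ and $a(u,E,B_E)\le1-t$. Moreover $\operatorname{irr}(\kappa(u)/F)$ is bounded.

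(c) In both cases, $\operatorname{sdeg}(\kappa(v)/F)$ is bounded.

*Proof.* If $C=E$, then $\kappa(v)=K(E)$. Parts (a) and (c) then follow from Theorem 4.1 for the trivial valuation.

Suppose $C\ne E$. Using the klt pair $(Y,(1-\epsilon)(E+B_Y))$, extract $S$ by a morphism $Y'\to Y$ with $Y'$ $\mathbb Q$-factorial. The crepant pullback of $E+B_Y$ is $E'+bS+B'$, with $b\ge t$ and $B'\ge0$.

The map $E'\to E$ is surjective, and $S$ is the preimage of $C$. So some component $P$ of $E'\cap S$ dominates $C$. Since $S$ is $\mathbb Q$-Cartier, $P$ has codimension two in $Y'$.

As $(Y',E'+bS)$ is lc and $P\subset S$, the pair $(Y',E')$ is plt at the generic point of $P$. By surface adjunction [K, 3.35–3.36], $E'$ is regular there. Moreover, there is an integer $m\ge1$ such that $mS$ is Cartier there and $\operatorname{Diff}_{E'}(0)$ has coefficient $1-1/m$ at $P$. Thus $u=\operatorname{ord}_P$ satisfies
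$$1-a(u,E,B_E)\ge1-\frac1m+\frac bm\ge b\ge t.$$
Theorem 4.1 now gives (b).

For (c), consider the complete geometric surface germ of $Y'$ at the generic point of $P$. It is klt, so it is the quotient of a regular germ by a finite group acting freely in codimension one. An lc boundary on a regular surface germ has multiplicity at most two. Pulling back $E'+bS$ shows that $S$ has at most $1/t$ geometric branches along $P$.

So a point $q$ of the normalisation of $S$ lying over the generic point of $P$ satisfies $[\kappa(q):K(P)]\le1/t$. The algebraic closure of $F$ in $K(S)$ lies in the normal local ring at $q$, and hence embeds in $\kappa(q)$. Therefore
$$\operatorname{sdeg}(\kappa(v)/F)\le\operatorname{irr}(\kappa(q)/F)\le t^{-1}\operatorname{irr}(\kappa(u)/F).\qquad∎$$

The centre $C$ may be a closed point, and then it is of no use for induction on codimension. The following proposition removes this difficulty.

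**Proposition 5.3.** There are a normal variety $X$, birational over $Z$, on which $v$ is centred at a closed point, and a good blow-up $Y\to X$ on which the centre of $v$ has positive dimension.

*Proof.* Call a variety $X$, birational over $Z$, *admissible* if:

- $X$ is $\mathbb Q$-factorial and klt;
- $v$ is centred at a closed point $x\in X$;
- $v$ has log discrepancy $\le1-t$ for some lc $\mathbb Q$-pair on $X$.

A good blow-up on which $v$ is centred at a closed point is admissible. So either the good blow-up of $Z$ already proves the proposition, or an admissible variety exists.

**Step 1: two invariants.** For admissible $X$, let $X_S\to X$ be the extraction of $S$. Put
$$c=c(X)=\operatorname{lct}(X_S;S)\in[t,1].$$
Let $\nu(X)\ge1$ be the number of lc centres of $(X_S,cS)$. They all lie in $S$, and $X_S$ is klt.

Over $X$ we have $K_{X_S}+cS\sim_{\mathbb Q}\lambda S$, where $\lambda=a(v,X,0)-1+c$. If $\lambda\le0$, then $cS$ is at most the crepant pullback of the zero boundary on $X$. This would make $(X_S,cS)$ klt, which it is not. So $\lambda>0$, and
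$$-(K_{X_S}+cS)\text{ is ample over }X.\tag{5.1}$$

**Step 2: $X$ has a good blow-up whose only exceptional divisor $E$ is an lc place of $(X_S,cS)$.** We use the construction of plt blow-ups due to Prokhorov and Kudryavtsev.

By (5.1), we can choose a general $G\ge0$ with $K_{X_S}+cS+G\sim_{\mathbb Q}0$ over $X$, such that $(X_S,cS+G)$ is lc with the same lc places as $(X_S,cS)$. Let $G_X$ be its pushforward. Then $(X,G_X)$ is lc, its only lc centre is $x$, and $a(v,X,G_X)=1-c\le1-t$.

Take a $\mathbb Q$-factorial dlt modification $\widetilde X\to X$ of this pair, with reduced exceptional divisor $D=\sum E_i\ne0$. The crepant pullback of $(1-\epsilon)G_X$ is an effective klt boundary, so $\widetilde X$ is of Fano type over $X$. Run an MMP over $X$ for
$$K_{\widetilde X}+D\sim_{\mathbb Q}\sum a(E_i,X,0)E_i.$$

All coefficients on the right are positive. By the negativity lemma, the MMP contracts every $E_i$. Since $X$ is $\mathbb Q$-factorial, it ends with $X$. Its last step is therefore a divisorial contraction $Y\to X$ of one component $E$.

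The pair $(Y,E)$ is dlt with $E$ prime, hence plt. Also $-(K_Y+E)$ is ample over $X$, so $E$ is of Fano type. Together with the crepant pullback of $G_X$, this is the required good blow-up.

**Step 3: if $v$ is centred at a closed point of $Y$, then either $c(Y)>c(X)$, or $c(Y)=c(X)$ and $\nu(Y)<\nu(X)$.**

Let $Y_S\to Y$ be the extraction of $S$, and let $S',E'$ be the transforms of $S,E$ on $Y_S$. The birational map $\phi:Y_S\dashrightarrow X_S$ contracts only $E'$, and its inverse contracts no divisor. On a common resolution $p:W\to Y_S$, $q:W\to X_S$, put
$$R=q^*(K_{X_S}+cS)-p^*(K_{Y_S}+cS').$$

We have $p_*R=E'$, because $E$ is an lc place of $(X_S,cS)$. By (5.1), $-R$ is $p$-nef. The negativity lemma [KM, Lemma 3.39] shows that $R\ge0$ and that $\operatorname{Supp}R$ is a union of fibres of $p$. For every divisorial $u$,
$$a(u,Y_S,cS')=a(u,X_S,cS)+u(R).\tag{5.2}$$
Hence $c(Y)\ge c$.

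Suppose $c(Y)=c$, and put $U=Y_S\setminus p(\operatorname{Supp}R)$. This open set is disjoint from $E'$. By (5.2), it contains the generic point of every lc centre of $(Y_S,cS')$.

A curve $\gamma$ in a fibre of $p$ over $U$ has $R\cdot\gamma=0$. By (5.1), it is contracted by $q$. So, by rigidity, $\phi|_U$ is a morphism. It contracts no divisor.

We check that $\phi|_U$ is an open immersion. Let $\xi\in U$ and $0\ne f\in\mathcal O_{U,\xi}$. Since $X_S$ is $\mathbb Q$-factorial, we can write $f^m=f_1/f_2$ for some $m\ge1$, where the $f_i$ are regular at $\phi(\xi)$ and their divisors have no common component there. As no divisor is contracted, their divisors have no common component at $\xi$ either. So $f_2$ is a unit at $\xi$, and hence at $\phi(\xi)$. By normality, $f$ is regular at $\phi(\xi)$. Thus the separated birational morphism $\phi|_U$ induces isomorphisms of local rings, and it is an open immersion.

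Consequently, the lc centres of $(Y_S,cS')$ inject into the set of lc centres of $(X_S,cS)$ that meet $\phi(U)$. The centre of $E$ on $X_S$ is an lc centre. It does not meet $\phi(U)$, because $E'$ does not meet $U$. Hence $\nu(Y)<\nu(X)$.

**Step 4: termination.** If the proposition failed, repeating Step 2 would give an infinite sequence of admissible varieties of dimension $d$. By Step 3, their thresholds $c$ would be non-decreasing, and hence eventually constant by (T5). From then on, the positive integers $\nu$ would strictly decrease. This is impossible. ∎

*Proof of Theorem 5.1.* We use induction on $d$, for all $t$ and all ground fields at once.

Lemma 5.2(c), applied to the good blow-up of $Z$, bounds $\operatorname{sdeg}(\kappa(v)/\kappa(z))$. Take $Y\to X$ from Proposition 5.3, and put $F=\kappa(x)$. This is a finite extension of $\kappa(z)$ inside $\kappa(v)$. So $[F:\kappa(z)]$ is bounded, regardless of how many blow-ups were needed. It therefore suffices to prove the bounds over $F$.

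Let $C$ be the centre of $v$ on $Y$. If $C=E$, apply Lemma 5.2(a). Otherwise $1\le\dim C\le d-2$. Put $L=K(C)$, and take $u$ from Lemma 5.2(b).

Both $Y$ and $E$ are of klt type. Lemma 2.2, applied to their identity maps, gives klt pairs on them for which $v$ and $u$, respectively, have log discrepancy $\le1-t/2$. The centre $C$ has codimension less than $d$ in both varieties. By induction, $\operatorname{corr}(\kappa(v)/L)$ and $\operatorname{corr}(\kappa(u)/L)$ are bounded.

Since $\operatorname{trdeg}_L\kappa(v)=\operatorname{trdeg}_L\kappa(u)+1$, Lemma 2.1(b) gives
$$\operatorname{corr}(\kappa(v)/F)\le\operatorname{corr}(\kappa(v)/L)\operatorname{corr}(\kappa(u)/L)\operatorname{irr}(\kappa(u)/F).$$
The right side is bounded.

Now suppose $d\le4$. By induction, $\operatorname{irr}(\kappa(v)/L)$ is bounded. Either $C$ is a divisor on $E$, so that $L=\kappa(u)$, or $C$ is a curve, so that Lemma 2.1(c) applies. In both cases
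$$\operatorname{irr}(L/F)\le\operatorname{irr}(\kappa(u)/F).$$
Lemma 2.1(a) now bounds $\operatorname{irr}(\kappa(v)/F)$. ∎

The last displayed inequality is the only place where the restriction $d\le4$ is needed.

## 6. Proofs of the main statements

*Proof of Theorem 1.1.* Localise at the generic point $z$ of $T$, so that $\dim X\le d$. By the usual rational polytope argument, $B$ is a limit of rational boundaries $B'$ with the same support, such that $(X,B')$ is lc and $K_X+B'\sim_{\mathbb Q}0$ over $Z$. Replacing $t$ by $t/2$, we may assume that $B$ is rational.

We first check that the Fano type hypothesis implies the more general one. The generic fibre is rationally connected by [Z]. Applying (T2) to the klt pair of Lemma 2.2 gives a generalised klt pair on $Z$. On a resolution, its nef part is nef and big over $Z$. It can therefore be absorbed into the boundary, as in the proof of Lemma 2.2. So $Z$ is of klt type.

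Let $v=\operatorname{ord}_S$, and let $w$ be the induced valuation of $K(Z)$. Theorem 4.1 bounds $\operatorname{irr}(\kappa(v)/\kappa(w))$. If $T=Z$, we are done.

Otherwise $w$ is divisorial with centre $z$. By (T2), it has log discrepancy $\le1-t$ for a generalised lc pair on $Z$. Shrink $Z$ so that it is of klt type. Lemma 2.2, applied to the identity, gives a klt pair on $Z$ for which $w$ has log discrepancy $\le1-t/2$.

Theorem 5.1 now bounds $\operatorname{corr}(\kappa(w)/K(T))$. It also bounds $\operatorname{irr}(\kappa(w)/K(T))$ when $\operatorname{codim}T\le4$. We conclude by Lemma 2.1(a). ∎

The proof of Lemma 2.2 works equally with real coefficients. So in the Fano type case, Theorem 1.1 also holds for the generalised pairs considered in [JQ].

*Proof of Corollary 1.2.* For the Question, apply Theorem 1.1(1) and take $C$ to be a resolution of $S$.

For the second assertion, $D\sim_{\mathbb Q}0$ over $Z$, so $-(K_X+tD)$ is ample over $Z$. Adding a general effective representative of this class gives a Fano type log Calabi–Yau fibration in which $D$ has coefficient $t$. ∎

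*Proof of Corollary 1.3.* Part 1 follows from $\operatorname{sdeg}\le\operatorname{corr}$.

By Theorem 1.1(2), the generic fibre of $S\to T$ is dominated by a variety $V$ that is finite étale of degree $\le N$ over an open subset of an affine space over $K(T)$. The preimages of rational points are dense in $V$ and have degree $\le N$. Their images prove Part 2.

For Part 3, the components of the preimages of general lines cover a dense subset of $V$ and have gonality $\le N$. A general such curve is not contracted by a given non-constant map. By Lemma 2.1(c), its image also has gonality $\le N$. ∎

*Proof of Proposition 1.4.* Write the function field as $k(x_1,\dots,x_n)(y)$, where $y$ is integral over $k[x_1,\dots,x_n]$ with minimal polynomial
$$y^\delta+a_1(x)y^{\delta-1}+\dots+a_\delta(x).$$
Choose $m\ge1$ with $\deg a_i\le im$ for all $i$. Homogenising gives a prime divisor $S$ of degree $\delta m$ on the klt Fano variety $X=\mathbb P(1^{n+1},m)$.

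The equation is monic in $y$. So $S$ avoids the vertex, and has multiplicity at most $\delta$ at every point. Hence $(X,\frac1\delta S)$ is lc. The divisor $-(K_X+\frac1\delta S)$ has degree $n+1$, so it is ample. Adding a general effective representative of it gives the required pair. ∎

## References

[ADK] D. Abramovich, J. Denef, K. Karu, *Weak toroidalization over non-closed fields*, arXiv:1010.6171.

[B19] C. Birkar, *Anti-pluricanonical systems on Fano varieties*, Ann. of Math. 190 (2019).

[B21] C. Birkar, *Singularities of linear systems and boundedness of Fano varieties*, Ann. of Math. 193 (2021).

[BCHM] C. Birkar, P. Cascini, C. Hacon, J. McKernan, *Existence of minimal models for varieties of log general type*, J. Amer. Math. Soc. 23 (2010).

[BL] C. Birkar, K. Loginov, *Bounding non-rationality of divisors on 3-fold Fano fibrations*, arXiv:2007.15754.

[BQ24] C. Birkar, S. Qu, *Irrationality of degenerations of Fano varieties*, arXiv:2401.07233.

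[BQ25] C. Birkar, S. Qu, *Stein degree on log Calabi–Yau fibrations*, arXiv:2509.20948.

[BQ26] C. Birkar, S. Qu, *Stein degree over fields of characteristic zero*, arXiv:2610.16205.

[BZ] C. Birkar, D.-Q. Zhang, *Effectivity of Iitaka fibrations and pluricanonical systems of polarized pairs*, Publ. Math. IHÉS 123 (2016).

[F] S. Filipazzi, *On a generalized canonical bundle formula and generalized adjunction*, arXiv:1807.04847.

[FS] S. Filipazzi, R. Svaldi, *On the connectedness principle and dual complexes for generalized pairs*, Forum Math. Sigma 11 (2023).

[HMX] C. Hacon, J. McKernan, C. Xu, *ACC for log canonical thresholds*, Ann. of Math. 180 (2014).

[JQ] X. Jiang, S. Qu, *Stein degree on birational log Calabi–Yau fibrations*, arXiv:2611.25501.

[K] J. Kollár, *Singularities of the Minimal Model Program*, Cambridge University Press, 2013.

[KM] J. Kollár, S. Mori, *Birational Geometry of Algebraic Varieties*, Cambridge University Press, 1998.

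[LaM] R. Lazarsfeld, O. Martin, *Measures of association between algebraic varieties*, Selecta Math. 29 (2023).

[LyM] S. Lyu, T. Murayama, *The relative minimal model program for excellent algebraic spaces and analytic spaces in equal characteristic zero*, arXiv:2209.08732.

[MN] M. Mustață, J. Nicaise, *Weight functions on non-archimedean analytic spaces and the Kontsevich–Soibelman skeleton*, Algebr. Geom. 2 (2015).

[O] OpenAI, *Arithmetic Stein-degree bounds for log Calabi–Yau pairs*, preprint, September 2026, as cited in [BQ26] and [JQ].

[X] C. Xu, *Finiteness of algebraic fundamental groups*, Compos. Math. 150 (2014).

[Z] Q. Zhang, *Rational connectedness of log $\mathbb Q$-Fano varieties*, J. Reine Angew. Math. 590 (2006).
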